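\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bR}{\mathbb R}
\newcommand{\vA}{\mathcal A}
\newcommand{\vG}{\mathcal G}
\newcommand{\vH}{\mathcal H}
\newcommand{\vK}{\mathcal K}
\newcommand{\vP}{\mathcal P}
\newcommand{\vS}{\mathcal S}
\newcommand{\vX}{\mathcal X}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Boltzmann flow past an obstacle]{On the steady Boltzmann flow past an obstacle\\ in dimension two}
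\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With two position variables, the Green operator of the Boltzmann equation linearized at a moving Maxwellian diverges as the velocity tends to zero. By a threshold analysis of this singularity we construct the steady flow of a hard-sphere gas past a diffusely reflecting cylinder of arbitrary cross-section at small Mach number, and we calculate the leading terms of the drag and of the heat loss.
\end{abstract}

\maketitle

\section{Introduction}

The flow of a gas past a body is one of the basic boundary value problems of kinetic theory. If the body is an infinite cylinder perpendicular to the stream, the distribution function depends on two position variables and three velocity variables, and a steady flow is a solution of
\be\label{B}
v\cdot\na_xF=Q(F,F),\qquad (x,v)\in\Om\times\bR^3 .
\ee
Here $\Om=\bR^2\setminus\overline O$, where $O$ is a nonempty bounded open set with $C^2$ boundary, and $\bR^2$ is identified with $\bR^2\times\{0\}\subset\bR^3$. We assume that $\Om$ is connected. The obstacle $O$ need not be convex or connected. The collision operator is that of hard spheres,
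\[
Q(F,F)(v)=\int_{\bR^3}\int_{S^2}|(v-v_*)\cdot\omega|\,\big(F(v')F(v_*')-F(v)F(v_*)\big)\,d\omega\,dv_*,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The size of $O$ is arbitrary, and hence so is the Knudsen number. Put
\[
\mu(v)=(2\pi)^{-\frac32}e^{-\frac{|v|^2}2},\quad \mu_c(v)=\mu(v-c),\quad M_\theta(v)=(1+\theta)^{-\frac52}\mu\big(v/\sqrt{1+\theta}\big).
\]
Let $n$ be the unit normal on $\p\Om$ pointing into $\Om$. The wall is at rest, has temperature $1+\theta$, and reflects the molecules diffusely:
\be\label{BC}
F(x,v)=M_w(v)\int_{u\cdot n<0}F(x,u)\,|u\cdot n|\,du,\qquad x\in\p\Om,\ v\cdot n>0,
\ee
where $M_w$ is the multiple of $M_\theta$ such that $\int_{v\cdot n>0}M_w\,v\cdot n\,dv=1$. Far from the obstacle the gas moves with a given velocity $c\in\bR^2$. We impose this in the form
\be\label{inf}
F=\mu_c+\sqrt{\mu_c}\,f,\qquad \lim_{R\to\infty}\ \esssup_{|x|>R,\ v\in\bR^3}\w v^4|f(x,v)|=0,
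\ee
where $\w v=(1+|v|^2)^{1/2}$.

With three or more position variables, the problem was solved for small $c$ by Ukai and Asano \cite{ua1,ua2}, who considered convex obstacles and several reflection laws and also proved stability. A temperature difference was added in \cite{uyz}, and the hydrodynamic limit in dimension three was obtained by Esposito, Guo and Marra \cite{egm}. These works do not cover dimension two, where the problem linearized at $c=0$ exhibits the Stokes paradox, as shown by Cercignani \cite{ce}. For the Navier--Stokes equations, the paradox was explained by Oseen and by Lamb \cite{la}, who found that the drag on a circular cylinder is of order $|c|/\log(1/|c|)$. The nonlinear existence theorem is due to Finn and Smith \cite{fs}; see also \cite{ga,kr}. In kinetic theory, the flow past a circular cylinder has been calculated by matched asymptotic expansions for a model equation \cite{ys}. To our knowledge, the existence of a solution of \eqref{B}--\eqref{inf} with $c\ne0$ has remained open, even for a disc.

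The force exerted on the obstacle and the energy that it gives to the gas are
\[
\mathsf D=-\int_{\p\Om}\int_{\bR^3}v\,(v\cdot n)F\,dv\,dS,\qquad
\mathsf H=\int_{\p\Om}\int_{\bR^3}\frac{|v|^2}2(v\cdot n)F\,dv\,dS .
\]
Let $\eta>0$ and $\kappa>0$ be the viscosity and the thermal diffusivity of the gas (see Theorem \ref{EP}). Our result is the following.

\begin{theorem}\label{main}
There exist $c_0,\epsilon,C>0$, depending only on $\Om$, with the following properties. Let $0<|c|\le c_0$, $|\theta|\le|c|$ and $\ell=\log(1/|c|)$.

{\rm(a)} Problem \eqref{B}--\eqref{inf} has a nonnegative solution such that, for almost every $v$,
\be\label{size}
\w v^4\|f(\cdot,v)\|_{L^\infty(\Om)}\le C|c|,\qquad
\w v^4\|f(\cdot,v)\|_{L^{3,\infty}(\Om)}\le C\frac{|c|^{1/3}}{\ell}.
\ee

{\rm(b)} It is the only solution for which these two quantities are bounded by $\epsilon\ell|c|$ and $\epsilon|c|^{1/3}$, respectively.

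{\rm(c)} One has
\be\label{drag}
\Big|\mathsf D-\frac{4\pi\eta\,c}{\ell}\Big|+\Big|\mathsf H-\frac{5\pi\kappa\,\theta}{\ell}\Big|\le C\frac{|c|}{\ell^2}.
\ee
\end{theorem}

Thus the leading term of Lamb's formula is valid for the Boltzmann equation, whatever the shape of the obstacle and the Knudsen number. The constants are not claimed to be uniform in the Knudsen number, and we do not study the stability of the flow.

The method comes from the work of Novak and Wang \cite{nw} on the Kramers--Fokker--Planck operator in dimension one, whose free resolvent has a singular part of rank one at the threshold zero. They remove this part and show that the rest leads to an invertible Fredholm operator, by means of a conservation law for the flux and an energy identity with a cut-off. The leading coefficient is then found from the fact that the Maxwellian solves the threshold equation. We follow these steps, with $c$ in the role of the spectral parameter and the wall in the role of the potential. On localized sources, the free Green operator has the form
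\be\label{intro}
G_c=\tau_c\Lambda_cm_c+G_c^\flat,\qquad \Lambda_c=\ell\Lambda+O(1),
\ee
where $G_c^\flat$ has a limit as $c\to0$, $\tau_c$ is a shift in velocity, and $m_c$ measures the momentum and the heat supplied by the source. The singular part has rank four. We prove that its amplitude $\Lambda_cm_c$ stays bounded in the exterior problem. The obstacle can therefore supply only $O(|c|/\ell)$ momentum, and this factor $1/\ell$ is the small parameter of the nonlinear problem.

Two further difficulties have to be dealt with. The wall is not a compact perturbation in $L^\infty$. We replace compactness by weak compactness, a device known in neutron transport \cite{mk}. Moreover, the wake decays so slowly that the nonlinearity is critical. We work in $L^{3,\infty}$, where pointwise bounds on Fourier multipliers suffice, as in H\"ormander's theorem \cite{ho}. Norms with the supremum in $v$ taken last are borrowed from \cite{ua1}, and the truncation that gives positivity is due to Arkeryd and Nouri \cite{an}.

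Section 2 collects facts on the collision operator and on free transport. The expansion \eqref{intro} is proved in Section 3. In Section 4 we study the exterior problem at the threshold $c=0$. The linearized problem for small $c\neq0$ is solved in Section 5, and Theorem \ref{main} is proved in Section 6.

\medskip
\noindent{\bf Notation.} Let $\vH=L^2(\bR^3_v)$, with scalar product $(\cdot,\cdot)$. If $Y$ is a Banach function space on $\bR^2_x$, then $Y(\vH)$ is the corresponding space of $\vH$-valued functions, and $Y_m$ is the space with norm
\[
\|f\|_{Y_m}=\esssup_v\ \w v^m\|f(\cdot,v)\|_Y .
\]
We use for $Y$ the spaces $L^p$, the weak spaces $L^{p,\infty}$ with $1<p<\infty$ (equipped with a norm), and
\[
Z=e^{-\sigma|x|}L^\infty,\qquad W=\w xL^\infty,
\]
where $\sigma>0$ is fixed in Section 2. A function $f\in L^\infty_m$ \emph{vanishes at infinity} if $\|1_{|x|>R}f\|_{L^\infty_m}\to0$ as $R\to\infty$, that is, if it lies in the closure of $Z_m$. Let $\vX$ be the Banach space of $f\in L^\infty_4\cap L^{3,\infty}_4$ that vanish at infinity in $L^\infty_4$. Functions are real, except in Fourier variables. We write $\chi_R=\chi(x/R)$, where $\chi\in C_0^\infty(\bR^2)$ is nonnegative and equals $1$ on the unit disc. Constants are independent of $c$ and of $\theta\in[-|c|,|c|]$, and the dependence of operators on $\theta$ is not displayed. In particular, the index $0$ means $c=\theta=0$. The number $c_0\le 1/10$ will be decreased finitely many times.

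\section{Preliminaries}

Let $\tau_c\vp(v)=\vp(v-c)$. For $F=\mu_c+\sqrt{\mu_c}f$, equation \eqref{B} becomes
\[
v\cdot\na_xf+L_cf=\Gamma_c(f,f),\qquad L_c=\tau_cL_0\tau_c^{-1}=\nu_c-K_c,
\]
where $\Gamma_c$ is the symmetric bilinear map with $\Gamma_c(f,f)=\mu_c^{-1/2}Q(\sqrt{\mu_c}f,\sqrt{\mu_c}f)$. The following facts are classical \cite[Chapter 7]{cip}. The operator $L_0$ is selfadjoint and nonnegative in $\vH$, with null space
\[
N=\mathrm{span}\{1,v_1,v_2,v_3,|v|^2\}\sqrt\mu .
\]
The function $\nu_0(v)$ is Lipschitz and comparable to $\w v$. The integral kernel of $K_0$ is, with $w=v-u$,
\be\label{kernel}
k(v,u)=e^{-\frac{|w|^2}8}\Big(C_1|w|^{-1}e^{-\frac{((v+u)\cdot w)^2}{8|w|^2}}-C_2|w|\,e^{-\frac{|v+u|^2}8}\Big).
\ee
Let $\Pi_c$ be the orthogonal projection onto $N_c=\tau_cN$. Then $\Pi_c\Gamma_c=0$. Minkowski's and H\"older's inequalities, together with $\w v\le\w{v'}\w{v'_*}$, give
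\be\label{Gamma}
\|\Gamma_c(f,f')\|_{Y_3}\le C\|f\|_{Y'_4}\|f'\|_{Y'_4}
\ee
for $(Y,Y')=(L^\infty,L^\infty)$, $(L^2,L^4)$ and $(L^{3/2,\infty},L^{3,\infty})$.

We need the spectral decomposition of Ellis--Pinsky and Ukai \cite{ep,uk}; see also \cite{bu}.

\begin{theorem}\label{EP}
For every small $\delta>0$ there exist $C,\gamma>0$ such that, for $t\geq 0$ and $\xi\in\bR^3\setminus\{0\}$,
\[
\Big\|e^{-t(L_0+i\xi\cdot v)}-1_{|\xi|\le\delta}\sum_{j=1}^4e^{-t\lambda_j(|\xi|)}P_j(\xi)\Big\|_{\vH\to\vH}\le Ce^{-\gamma t}.
\]
Here $\mathrm{Re}\,\lambda_j\geq|\xi|^2/C$ and, for some $\eta,\kappa>0$,
\[
\lambda_1=\eta|\xi|^2+O(|\xi|^3),\quad\lambda_2=\kappa|\xi|^2+O(|\xi|^3),\quad\lambda_{3,4}=\pm i\sqrt{5/3}\,|\xi|+O(|\xi|^2).
\]
Moreover $P_j(\xi)=P_j^0(\omega)+O(|\xi|)$ in norm, where $\omega=\xi/|\xi|$ and the $P_j^0(\omega)$ are orthogonal projections with sum $\Pi_0$. The range of $P_1^0(\omega)$ is $\{b\cdot v\sqrt\mu;\ b\perp\omega\}$, and that of $P_2^0$ is spanned by $(|v|^2-5)\sqrt\mu$.
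\end{theorem}

Fix $a>0$ such that $\nu_c\ge4a\w v$ for $|c|\le1$, and take $\sigma=a/2$. Define
\[
A_c\vp=\int_0^\infty e^{-t\nu_c}\vp(x-tv,v)\,dt,\qquad A^\sharp\vp=\int_0^\infty e^{-at\w v}\vp(x-tv,v)\,dt,
\]
so that $A_c$ inverts $v\cdot\na_x+\nu_c$ on the whole plane. Let $K^\sharp$ be the convolution in $v$ with $k^\sharp(w)=|w|^{-1}e^{-|w|^2/9}$. The kernel of $K_c$ is $k(v-c,u-c)$, and the shift does not change $w$ in \eqref{kernel}. Hence
\be\label{dom}
\begin{aligned}
|A_c\vp|&\le A^\sharp|\vp|,& |(A_c-A_0)\vp|&\le C|c|A^\sharp|\vp|,\\
|K_c\vp|&\le CK^\sharp|\vp|,\qquad& |(K_c-K_0)\vp|&\le C|c|K^\sharp|\vp| .
\end{aligned}
\ee
For each of our spaces $Y$, translation by $y$ has norm at most $Ce^{\sigma|y|}$, and $k^\sharp\in L^2(\bR^3)$. Therefore the operators
\be\label{maps}
A^\sharp:Y_m\to Y_{m+1},\qquad K^\sharp:Y_m\to Y_m,\qquad K^\sharp:Y(\vH)\to Y_0
\ee
are bounded. The next lemma is a form of the well-known smoothing effect of two collisions.

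\begin{lemma}\label{smooth}
Let $\vS=K^\sharp A^\sharp K^\sharp$, and let $(p,q)=(2,4)$ or $(4,\infty)$. For every $v$,
\[
\|\vS\vp(\cdot,v)\|_{L^q}\le C\int_{\bR^3}e^{-|v-u|^2/36}\|\vp(\cdot,u)\|_{L^p}\,du .
\]
When $q=\infty$, the bound holds at every point $x$.
\end{lemma}

\begin{proof}
Write the intermediate velocity as $(z,z_3)\in\bR^2\times\bR$ and make the change of variables $y=tz$. This gives $|\vS\vp(\cdot,v)|\le\int\varrho_{v,u}*|\vp(\cdot,u)|\,du$, where
\[
\varrho_{v,u}(y)=\int_0^\infty e^{-at}\,t^{-2}I(y/t)\,dt,\qquad I(z)=\int_\bR k^\sharp(v-(z,z_3))\,k^\sharp((z,z_3)-u)\,dz_3 .
\]
One has
\[
k^\sharp(w)k^\sharp(w')\le e^{-|w+w'|^2/36}\big(|w|^{-2}e^{-|w|^2/9}+|w'|^{-2}e^{-|w'|^2/9}\big).
\]
Thus $I$ is bounded by $Ce^{-|v-u|^2/36}$ times the sum of two translates of $|z|^{-1}e^{-|z|^2/9}\in L^{4/3}(\bR^2)$. Since $\|t^{-2}I(\cdot/t)\|_{L^{4/3}}=t^{-1/2}\|I\|_{L^{4/3}}$, we get $\|\varrho_{v,u}\|_{L^{4/3}}\le Ce^{-|v-u|^2/36}$. Young's inequality finishes the proof.
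\end{proof}

\begin{cor}\label{corK}
The operator $\vK_c=(A_cK_c)^6$ is uniformly bounded from $L^2(\vH)$ to $L^2_4\cap L^\infty_4$, and from $Y(\vH)$ to $Y_4$ for $Y=L^\infty,L^{3,\infty},Z,W$. In each case $\|\vK_c-\vK_0\|=O(|c|)$.
\end{cor}

\begin{proof}
By Lemma \ref{smooth}, $(A^\sharp K^\sharp)^4=A^\sharp\vS A^\sharp\vS$ maps $L^2(\vH)$ to $L^\infty_2$. The rest follows from \eqref{dom} and \eqref{maps}.
\end{proof}

If $f\in L^\infty_4$ and $v\cdot\na_xf\in L^\infty_3$ in $\Om$, then $f$ is Lipschitz along almost every characteristic. Boundary values are understood in this sense. They obey the same bound as $f$, and Green's formula holds. For large $R$ it gives
\be\label{green}
-2\int_\Om\chi_R\,(v\cdot\na_xf,f)\,dx=\int_\Om((v\cdot\na\chi_R)f,f)\,dx+\int_{\p\Om}((v\cdot n)f,f)\,dS .
\ee
Since $\|\vp\|_{L^2(E)}^2\le C|E|^{1/3}\|\vp\|_{L^{3,\infty}}^2$ for a set $E$ of measure $|E|$, one also has
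\be\label{far}
\Big|\int((v\cdot\na\chi_R)f,f)\,dx\Big|\le CR^{-1/3}\|f\|^2_{L^{3,\infty}_4}.
\ee

\section{The free resolvent in dimension two}

For $\xi\in\bR^2\setminus\{0\}$, put
\[
R_c(\xi)=(L_c+i\xi\cdot v)^{-1}=\tau_c(L_0+i\xi\cdot v+ic\cdot\xi)^{-1}\tau_c^{-1}.
\]
Fix a small $\delta$ and let $U=\{\xi\in\bR^2;\ 0<|\xi|\le\delta\}$. The singular modes span the space
\[
N'=\mathrm{span}\{v_1,v_2,v_3,|v|^2-5\}\sqrt\mu .
\]
Denote by $\Pi'$ the orthogonal projection onto $N'$. For $\xi\in U$, set
\[
E_c(\xi)=\frac{P_1^0(\omega)}{\eta|\xi|^2+ic\cdot\xi}+\frac{P_2^0}{\kappa|\xi|^2+ic\cdot\xi},\qquad p_c(\xi)=\frac1{|\xi|^2+|c\cdot\xi|}.
\]
Note that $E_c=\Pi'E_c\Pi'$. For $c\ne0$ we define $\Lambda_c=(2\pi)^{-2}\int_UE_c(\xi)\,d\xi$, a real operator on $N'$.

\begin{lemma}\label{symbol}
Let $|c|\le c_0$. For $\xi\in U$,
\be\label{sym}
\|E_c\|\le Cp_c,\quad\|R_c-\tau_cE_c\tau_c^{-1}\|\le\frac C{|\xi|},\quad\|R_c(1-\Pi_c)\|\le C|\xi|p_c .
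\ee
On any set $\{|\xi|\ge\delta'\}$ with $\delta'>0$, $R_c$ is uniformly bounded and $\|R_c-R_0\|\le C_{\delta'}|c|$. If $c\ne0$, then on $U$
\be\label{norms}
\|p_c\|_{L^1}+\||\xi|p_c\|^2_{L^2}\le C\ell,\quad\|p_c\|_{L^{3/2,\infty}}\le\frac C{|c|^{2/3}},\quad\||\xi|p_c\|_{L^{3,\infty}}\le\frac C{|c|^{1/3}}.
\ee
Finally, $\Lambda_c=\ell\Lambda+O(1)$, where in the above basis of $N'$
\be\label{Lambda}
\Lambda=\mathrm{diag}\Big(\frac1{4\pi\eta},\frac1{4\pi\eta},\frac1{2\pi\eta},\frac1{2\pi\kappa}\Big).
\ee
\end{lemma}

\begin{proof}
Taking the Laplace transform in Theorem \ref{EP} gives
\[
\tau_c^{-1}R_c\tau_c=1_U\sum_{j=1}^4\frac{P_j(\xi)}{\lambda_j+ic\cdot\xi}+O(1).
\]
If $\delta$ is small, the denominators are bounded below in modulus by $1/(Cp_c)$ for $j=1,2$, and by $|\xi|$ for $j=3,4$. Replacing $P_j$ and $\lambda_j$ by their leading terms for $j=1,2$ produces an error $O(|\xi|p_c+|\xi|^3p_c^2)=O(|\xi|^{-1})$. Also $P_j(\xi)(1-\Pi_0)=O(|\xi|)$, and $|\xi|p_c$ is bounded below on $U$. This proves \eqref{sym}. The assertions for $|\xi|\ge\delta'$ follow from the same formula and the resolvent identity, because $L_c-L_0$ is a bounded operator of norm $O(|c|)$.

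Choose coordinates with $c=(|c|,0)$. The set $\{p_c>1/t\}$ is contained in $\{|\xi_2|<\sqrt t,\ |\xi_1|<t/|c|\}$, and $\{|\xi|p_c>1/t\}$ is contained in $\{|\xi_2|<t,\ |\xi_1|<t^2/|c|\}$. This gives the two weak bounds. Next, $|\xi|^2p_c^2\le p_c$ and
\[
\int_Up_c\,d\xi=\int_{S^1}\log\Big(1+\frac\delta{|c\cdot\omega|}\Big)d\omega\le C\ell .
\]
For $\alpha=\eta$ or $\kappa$, one has
\[
\int_0^\delta\frac{dr}{\alpha r+ic\cdot\omega}=\frac\ell\alpha+O\big(1+\big|\log|\omega_1|\big|\big).
\]
Hence $\Lambda_c=\ell\Lambda+O(1)$ with $\Lambda=(2\pi)^{-2}\int_{S^1}(\eta^{-1}P_1^0(\omega)+\kappa^{-1}P_2^0)\,d\omega$, which is \eqref{Lambda}.
\end{proof}

We write $\hat s(\xi)=\int e^{-ix\cdot\xi}s(x)\,dx$. Recall that, by real interpolation, the Fourier transform maps $L^{3/2,\infty}$ to $L^{3,\infty}$, both for scalar and for $\vH$-valued functions.

\begin{lemma}\label{reduc}
Let $|c|\le c_0$. Suppose that $s\in L^2_3\cap L^\infty_3$ vanishes at infinity and that $R_c\hat s\in L^{3/2,\infty}(U;\vH)$. Let $u=G_cs$ be the inverse Fourier transform of $R_c\hat s$. Then $u\in\vX$,
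\be\label{free}
u=A_cK_cu+A_cs,
\ee
and
\begin{align*}
\|u\|_{L^\infty_4}&\le C\big(\|s\|_{L^2_3\cap L^\infty_3}+\|R_c\hat s\|_{L^1(U;\vH)}\big),\\
\|u\|_{L^{3,\infty}_4}&\le C\big(\|s\|_{L^2_3\cap L^\infty_3}+\|R_c\hat s\|_{L^{3/2,\infty}(U;\vH)}\big).
\end{align*}
It is the only solution of \eqref{free} in $\vX$.
\end{lemma}

\begin{proof}
Equation \eqref{free} holds because $A_c$ is the Fourier multiplier $(\nu_c+i\xi\cdot v)^{-1}$. By iteration,
\be\label{iter}
u=\sum_{j=0}^5(A_cK_c)^jA_cs+\vK_cu .
\ee
The sum is bounded in $L^2_4\cap L^\infty_4\subset L^{3,\infty}_4$ by \eqref{maps}. Split $u=u'+u''$, where $\hat u'=1_U\hat u$. Then $\|u''\|_{L^2(\vH)}\le C\|s\|_{L^2_3}$, and the norms of $u'$ in $L^\infty(\vH)$ and $L^{3,\infty}(\vH)$ are bounded by those of $\hat u'$ in $L^1(\vH)$ and $L^{3/2,\infty}(\vH)$. Corollary \ref{corK} gives the estimates.

The functions $s$, $u'$ and $u''$ are limits, in $L^\infty_3$, $L^\infty(\vH)$ and $L^2(\vH)$ respectively, of elements of $Z_3$, $Z(\vH)$ and $Z(\vH)$. For $u'$ this is the Riemann--Lebesgue lemma. Hence $u$ lies in the closure of $Z_4$.

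If $d\in\vX$ and $d=A_cK_cd$, then $v\cdot\na_xd+L_cd=0$ on $\bR^2$. Formula \eqref{green} without the boundary term, together with \eqref{far}, gives $L_cd=0$. Thus $d$ is constant along characteristics. As it vanishes at infinity, $d=0$.
\end{proof}

Let $\vG_c$ be the space of $g\in L^\infty_3\cap L^{3/2,\infty}_3$ that vanish at infinity in $L^\infty_3$ and satisfy $\Pi_cg=0$. For $c\neq0$ we introduce the norms
\begin{align*}
\tn f&=\|f\|_{L^\infty_4}+\ell|c|^{2/3}\|f\|_{L^{3,\infty}_4},\\
[g]&=\|g\|_{L^\infty_3}+\ell^{1/2}\|g\|_{L^2_3}+\ell|c|^{1/3}\|g\|_{L^{3/2,\infty}_3}.
\end{align*}
For $s\in Z_3$, set
\[
m_c(s)=\Pi'\tau_c^{-1}\int_{\bR^2}s\,dx\in N' .
\]
The maps $m_c$ converge in norm to $m_0$ as $c\to0$.

\begin{prop}\label{Gfree}
Let $0<|c|\le c_0$.

{\rm(a)} If $g\in\vG_c$, then $G_cg\in\vX$ and $\tn{G_cg}\le C[g]$.

{\rm(b)} If $s\in Z_3$, then $G_cs\in\vX$ and $\tn{G_cs}\le C(\ell|m_c(s)|+\|s\|_{Z_3})$.

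{\rm(c)} The operator $G_c^\flat=G_c-\tau_c\Lambda_cm_c:Z_3\to W_4$ converges in norm to an operator $G_0^\flat$ as $c\to0$. The function $G_0^\flat s$ solves \eqref{free} with $c=0$, and it belongs to $\vX$ if $m_0(s)=0$.
\end{prop}

\begin{proof}
(a) By \eqref{sym}, $\|R_c\hat g\|_\vH\le C|\xi|p_c\|\hat g\|_\vH$ on $U$. Minkowski's inequality in $L^{3/2,\infty}$ gives
\[
\|\hat g\|^2_{L^{3,\infty}(\vH)}\le C\int\|\hat g(\cdot,v)\|^2_{L^{3,\infty}}\,dv\le C\|g\|^2_{L^{3/2,\infty}_3}.
\]
By \eqref{norms} and H\"older's inequality,
\[
\|R_c\hat g\|_{L^1(U;\vH)}\le C\ell^{1/2}\|g\|_{L^2_3},\qquad\|R_c\hat g\|_{L^{3/2,\infty}(U;\vH)}\le C|c|^{-1/3}\|g\|_{L^{3/2,\infty}_3}.
\]
Apply Lemma \ref{reduc}, noting that $\ell|c|^{2/3}$ is bounded.

(b) Since $\|\hat s(\xi)-\hat s(0)\|_\vH\le C|\xi|\|s\|_{Z_3}$, \eqref{sym} gives
\be\label{rem}
\|R_c(\xi)\hat s(\xi)-\tau_cE_c(\xi)m_c(s)\|_\vH\le C|\xi|^{-1}\|s\|_{Z_3},\qquad\xi\in U,
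\ee
also for $c=0$. As $|\xi|^{-1}\in L^{3/2}(U)$, the assertion follows from \eqref{norms} and Lemma \ref{reduc}.

(c) One has
\be\label{flat}
G^\flat_cs=(2\pi)^{-2}\int_U\big(e^{ix\cdot\xi}R_c\hat s-\tau_cE_cm_c(s)\big)d\xi+u'',
\ee
where $\hat u''=1_{|\xi|>\delta}R_c\hat s$. By \eqref{rem} and $|e^{ix\cdot\xi}-1|\le|x||\xi|$, the integrand is bounded in $\vH$ by $C\w x|\xi|^{-1}\|s\|_{Z_3}$. So \eqref{flat} also makes sense for $c=0$, and this defines $G_0^\flat$.

The region $|\xi|<\delta'$ contributes $O(\delta')\|s\|_{Z_3}$ in $W(\vH)$, uniformly in $c$. On the rest of $U$, the operators $R_c$ and $\tau_cE_cm_c$ converge uniformly in norm, and so does $R_c$ outside $U$. Hence $G_c^\flat\to G_0^\flat$ in norm from $Z_3$ to $W(\vH)+L^2(\vH)$.

An element $e$ of $N_c$, regarded as a function constant in $x$, satisfies $e=A_cK_ce$. Therefore $G_c^\flat s$ satisfies \eqref{free} and \eqref{iter}. By Corollary \ref{corK}, the convergence holds in norm from $Z_3$ to $W_4$, and \eqref{free} passes to the limit. If $m_0(s)=0$, then \eqref{rem} shows that Lemma \ref{reduc} applies with $c=0$, and $G_0^\flat s=G_0s\in\vX$.
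\end{proof}

\section{Threshold spectral properties}

We first describe the wall as a localized perturbation of free transport. For $x\in\p\Om$, put $j_cf(x)=\int_{v\cdot n<0}f\sqrt{\mu_c}\,|v\cdot n|\,dv$. The function $\sqrt{\mu_c}f$ satisfies \eqref{BC} if and only if
\be\label{bc}
f=\mu_c^{-1/2}M_w\,j_cf\qquad\text{for }x\in\p\Om,\ v\cdot n>0 .
\ee
Let $t_b(x,v)=\inf\{t>0;\ x-tv\in\overline O\}\in[0,\infty]$, so that $t_b=0$ in $O$. For a function $\vp$ on $\bR^2\times\bR^3$ and a function $z$ on $\p\Om$, define
\[
A_c^D\vp=\int_0^{t_b}e^{-t\nu_c}\vp(x-tv,v)\,dt,\qquad J_cz=1_{0<t_b<\infty}\,e^{-t_b\nu_c}\,z(x-t_bv)\,\mu_c^{-1/2}M_w .
\]
We use Borel representatives. The change of variables $dx\,dv=|v\cdot n|\,dt\,dS\,dv$ shows that their choice is immaterial.

\begin{lemma}\label{wall}
The operator $1-j_cJ_c$ has a uniformly bounded inverse on $L^\infty(\p\Om)$. Set
\[
\vA_c=A_c^D+J_c(1-j_cJ_c)^{-1}j_cA_c^D,\qquad B_c=\vA_c-A_c .
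\]

{\rm(a)} For $\vp\in L^\infty_3$, $\vA_c\vp$ is the unique $f\in L^\infty_4$ that vanishes in $O$, solves $(v\cdot\na_x+\nu_c)f=\vp$ in $\Om$, and satisfies \eqref{bc}.

{\rm(b)} The operator $B_c:W_3\to Z_4$ is uniformly bounded, and $\|B_c-B_0\|=O(|c|)$.

{\rm(c)} The operator $K_0B_0K_0:W_4\to Z_3$ is weakly compact.
\end{lemma}

\begin{proof}
The value $j_cJ_cz(x)$ is the average of $1_{t_b<\infty}e^{-t_b\nu_c}z(x-t_bv)$ with respect to the probability measure $M_w|v\cdot n|\,dv$ on $\{v\cdot n<0\}$. Every $x\in\p\Om$ is touched by an open disc contained in $\Om$, of fixed radius $\rho$. If the angle between $(v_1,v_2)$ and $-n$ is at most $\pi/3$, then $t_b|v|\ge\rho$, so that $t_b\nu_c\ge4a\rho$. These velocities have probability $\sqrt3/2$. Hence $\|j_cJ_c\|$ is bounded by a constant less than one.

Integration along characteristics shows that a solution in (a) must satisfy $f=A_c^D\vp+J_cj_cf$, and conversely. Applying $j_c$ determines $j_cf$ and proves (a).

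Next,
\[
B_c\vp=-\int_{t_b}^\infty e^{-t\nu_c}\vp(x-tv,v)\,dt+J_c(1-j_cJ_c)^{-1}j_cA_c^D\vp .
\]
If $t\ge t_b$ or $x\in\p\Om$, then $|x|$ and $|x-tv|$ are at most $C+t|v|$. In that case
\[
e^{-t\nu_c}\le Ce^{-\sigma|x|}\w{x-tv}^{-2}e^{-at\w v}.
\]
Also $\mu_c^{-1/2}M_w\le Ce^{-|v|^2/8}$ and $|v|\sqrt{\mu_c}\le Ck^\sharp(v)$. With the notation $\tilde\vp=\w x^{-2}|\vp|$, we obtain
\be\label{Bbound}
|B_c\vp(x,v)|\le Ce^{-\sigma|x|}\Big(A^\sharp\tilde\vp(x,v)+e^{-|v|^2/8}\sup_{y\in\p\Om}(K^\sharp A^\sharp\tilde\vp)(y,0)\Big).
\ee
The differences between the factors $e^{-t\nu_c}$, $\mu_c^{-1/2}M_w$, $|v|\sqrt{\mu_c}$ and their values at $c=\theta=0$ satisfy the same bounds with an extra factor $C|c|$, and $\|j_cJ_c-j_0J_0\|=O(|c|)$. Thus \eqref{Bbound} holds for $B_c-B_0$ with an extra factor $|c|$. This proves (b).

Take $\vp=K_0\psi$ in \eqref{Bbound} and apply $K_0$. Both terms are then controlled by $\vS\tilde\psi$, and Lemma \ref{smooth} gives
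\[
\|K_0B_0K_0\psi\|_{Z_3}\le C\|\w v^3\w x^{-2}\psi\|_{L^4(\bR^2\times\bR^3)}\le C\|\psi\|_{W_4}.
\]
So the operator factors through a closed subspace of $L^4$, which is reflexive. This proves (c).
\end{proof}

The next lemma identifies the coefficient of the singular part of $G_c$ with a flux through the wall. It takes the place of the flux identity in \cite[Lemma 4.1]{nw}.

\begin{lemma}\label{flux}
Let $b\in Z_4$ and $g\in L^\infty_3$, with $\Pi_cg=0$. Suppose that $u\in L^\infty_4$ solves \eqref{free} with $s=g+K_cb$, and that $f=u+b$ satisfies $v\cdot\na_xf+L_cf=g$ in $\Om$. Then, for $\psi\in N'$ and large $R$,
\be\label{fl}
\int_{\p\Om}((v\cdot n)f,\tau_c\psi)\,dS=-\int((v\cdot\na\chi_R)f,\tau_c\psi)\,dx=(m_c(K_cb),\psi).
\ee
\end{lemma}

\begin{proof}
The vector field $(vf,\tau_c\psi)$ is divergence free in $\Om$, which gives the first equality. On the whole plane, $v\cdot\na_xu+L_cu=g+K_cb$. Hence
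\[
-\int((v\cdot\na\chi_R)u,\tau_c\psi)\,dx=\int\chi_R\,(K_cb,\tau_c\psi)\,dx\longrightarrow(m_c(K_cb),\psi)
\]
as $R\to\infty$. The contribution of $b$ to the middle term of \eqref{fl} tends to zero.
\end{proof}

We now look for solutions of the form $f=b+G_cK_cb$ and treat the amplitude $e=\Lambda_cm_c(K_cb)$ of the singular part as an additional unknown. This leads to the following operator on $Z_4\times N'$:
\be\label{P}
\vP_c(b,e)=\Big(b-B_cK_c\big(b+G_c^\flat K_cb+\tau_ce\big),\ \ \Lambda_c^{-1}e-m_c(K_cb)\Big).
\ee
By Lemma \ref{symbol}, $\Lambda_c$ is invertible for small $c\ne0$, and
\be\label{Linv}
\Lambda_c^{-1}=\ell^{-1}\Lambda^{-1}+O(\ell^{-2}).
\ee
We define $\vP_0$ by \eqref{P} with $\Lambda_0^{-1}$ replaced by $0$.

\begin{theorem}\label{thr}
The operator $\vP_0$ is invertible on $Z_4\times N'$.
\end{theorem}

\begin{proof}
We omit the index $0$. Let $T=BK(1+G^\flat K)$, which is bounded on $Z_4$. By Lemma \ref{wall},
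\[
T^2=B(1+KG^\flat)\,(KBK)\,(1+G^\flat K)
\]
is weakly compact. The space $Z_4$ is isomorphic to $L^\infty(\bR^5)$, hence to the space of continuous functions on a compact set. On such a space the product of two weakly compact operators is compact \cite[Section VI.7]{ds}. Thus $T^4$ is compact, and $1-tT$ is Fredholm for $0\le t\le1$, with index zero by continuity. Since $\vP$ differs from $\mathrm{diag}(1-T,1)$ by an operator of finite rank, it suffices to prove that $\vP$ is injective.

Let $\vP(b,e)=0$. Then $m(Kb)=0$, so that $G^\flat Kb\in\vX$ by Proposition \ref{Gfree}. Put
\[
f=e+w,\qquad w=b+G^\flat Kb\in\vX .
\]
From \eqref{free} and $e=AKe$ we get $f=AKf+b$. As $b=BKf$, it follows that $f=\vA Kf$. Hence $f$ vanishes in $O$, solves $v\cdot\na_xf+Lf=0$ in $\Om$, and satisfies \eqref{bc}.

Following \cite[Theorem 4.4]{nw}, we use the energy identity \eqref{green}:
\be\label{energy}
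2\int_\Om\chi_R\,(Lf,f)\,dx=\int((v\cdot\na\chi_R)f,f)\,dx+\int_{\p\Om}((v\cdot n)f,f)\,dS .
\ee
The boundary term is nonpositive. Indeed $M_w=\sqrt{2\pi}\mu$, and the Cauchy--Schwarz inequality gives
\[
\int_{v\cdot n>0}f^2\,v\cdot n\,dv=\sqrt{2\pi}\,(jf)^2\le\int_{v\cdot n<0}f^2|v\cdot n|\,dv .
\]
In the first term on the right of \eqref{energy}, write $f^2=w^2+2fe-e^2$. The contribution of $e^2$ is zero because $\int\na\chi_R\,dx=0$. That of $fe$ equals $-(m(Kb),e)=0$, by Lemma \ref{flux} with $u=e+G^\flat Kb$. That of $w^2$ tends to zero by \eqref{far}. Consequently $Lf=0$ in $\Om$.

Thus $f=(\alpha+\beta\cdot v+\gamma|v|^2)\sqrt\mu$ in $\Om$, with bounded coefficients, and $v\cdot\na_xf=0$. Comparing the powers of $v$, one finds
\[
\na\alpha=\na\gamma=\na\beta_3=0,\qquad\p_i\beta_j+\p_j\beta_i=0\quad(i,j=1,2).
\]
Since $\Om$ is connected, $(\beta_1,\beta_2)$ is an infinitesimal rigid motion. Being bounded, it is constant. So $f$ is independent of $x\in\Om$, and it equals $e$ because $w$ vanishes at infinity. By \eqref{bc}, $e$ coincides with a multiple of $\sqrt\mu$ on a half-space of velocities, hence everywhere. But $\sqrt\mu\notin N'$. Therefore $e=0$, $f=0$ and $b=BKf=0$.
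\end{proof}

\section{Low-speed expansion of the exterior problem}

Let $g\in\vG_c$, and let $h\in L^\infty_4$ be independent of $x$. Consider the problem
\be\label{lin}
v\cdot\na_xf+L_cf=g\ \text{ in }\Om,\qquad f-h\ \text{ satisfies }\eqref{bc}.
\ee
We extend $f$ by $h$ in $O$. By Lemma \ref{wall}(a), a function $f\in L^\infty_4$ is a solution if and only if $f-h=\vA_c(K_cf+g-\nu_ch)$. Since $A_c(\nu_ch)=h$, this is equivalent to
\be\label{int}
f=A_c(K_cf+g)+B_c(K_cf+g-\nu_ch).
\ee
Define the flux $\Phi(f)\in N'$ by
\[
(\Phi(f),\psi)=\int_{\p\Om}((v\cdot n)f,\tau_c\psi)\,dS,\qquad\psi\in N' .
\]

\begin{theorem}\label{linear}
If $c_0$ is small and $0<|c|\le c_0$, then \eqref{int} has a unique solution $f\in\vX$, and
\be\label{est}
\tn f\le C\big([g]+\|h\|_{L^\infty_4}\big).
\ee
Moreover, for every $e_*\in N'$,
\be\label{Phi}
\big|\Phi(f)-\ell^{-1}\Lambda^{-1}e_*\big|\le\frac C\ell\Big([g]+\|h-\tau_ce_*\|_{L^\infty_4}+\frac{|e_*|}\ell\Big).
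\ee
\end{theorem}

\begin{proof}
By \eqref{dom}, \eqref{Linv}, Proposition \ref{Gfree}(c) and Lemma \ref{wall}(b), $\vP_c\to\vP_0$ in norm as $c\to0$. Theorem \ref{thr} shows that $\vP_c^{-1}$ exists and is uniformly bounded for $|c|\le c_0$. Put
\[
y=B_c(g+K_cG_cg-\nu_ch),\qquad(b,e)=\vP_c^{-1}(y,0),\qquad f=G_cg+G_cK_cb+b .
\]
The second component of \eqref{P} says that $e=\Lambda_cm_c(K_cb)$. Hence $G_c^\flat K_cb+\tau_ce=G_cK_cb$, and the first component reads $b=B_c(K_cf+g-\nu_ch)$. On the other hand, \eqref{free} gives $f=A_c(K_cf+g)+b$. Thus $f$ solves \eqref{int}.

By Proposition \ref{Gfree}(a),
\[
\|b\|_{Z_4}+|e|\le C\|y\|_{Z_4}\le C\big([g]+\|h\|_{L^\infty_4}\big).
\]
The essential point is that $\ell|m_c(K_cb)|=\ell|\Lambda_c^{-1}e|\le C|e|$. Estimate \eqref{est} now follows from Proposition \ref{Gfree}(a) and (b).

For uniqueness, let $f\in\vX$ solve \eqref{int} with $g=h=0$, and put $b=B_cK_cf\in Z_4$. Then $f-b\in\vX$ solves \eqref{free} with $s=K_cb$, so $f=b+G_cK_cb$ by Lemma \ref{reduc}. It follows that $(b,\Lambda_cm_c(K_cb))$ is in the kernel of $\vP_c$. Hence $b=0$ and $f=0$.

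It remains to prove \eqref{Phi}. Lemma \ref{flux} gives $\Phi(f)=m_c(K_cb)=\Lambda_c^{-1}e$. The collision invariant $\tau_ce_*$ provides an explicit approximate solution: since $K_c\tau_ce_*=\nu_c\tau_ce_*$,
\[
\vP_c(0,e_*)=\big(-B_c(\nu_c\tau_ce_*),\ \Lambda_c^{-1}e_*\big).
\]
Subtracting this from $\vP_c(b,e)=(y,0)$, we obtain
\[
|e-e_*|\le C\big([g]+\|h-\tau_ce_*\|_{L^\infty_4}+\ell^{-1}|e_*|\big).
\]
Together with \eqref{Linv}, this proves \eqref{Phi}.
\end{proof}

\section{Steady solutions and their drag}

The Maxwellian $M_\theta$ satisfies \eqref{BC}. Therefore $F=\mu_c+\sqrt{\mu_c}f$ solves \eqref{B}--\eqref{BC} if and only if $f$ solves \eqref{lin} with
\[
g=\Gamma_c(f,f),\qquad h=\mu_c^{-1/2}(M_\theta-\mu_c).
\]
We fix this $h$. Taylor's formula gives
\be\label{h}
\|h-\tau_ce_*\|_{L^\infty_4}\le C|c|^2,\qquad e_*=\Big(-c\cdot v+\theta\,\frac{|v|^2-5}2\Big)\sqrt\mu\in N' .
\ee

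\begin{lemma}\label{bil}
If $f,f'\in\vX$, then $\Gamma_c(f,f')\in\vG_c$ and
\[
[\Gamma_c(f,f')]\le\frac C{\ell|c|}\tn f\,\tn{f'} .
\]
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{Gamma} and $\Pi_c\Gamma_c=0$. Suppose that $\tn f=\tn{f'}=1$. From $\|\vp\|_{L^4}^4\le C\|\vp\|_{L^\infty}\|\vp\|^3_{L^{3,\infty}}$ we get $\|f\|_{L^4_4}\le C(\ell|c|^{2/3})^{-3/4}$, and likewise for $f'$. By \eqref{Gamma},
\[
[\Gamma_c(f,f')]\le C\Big(1+\ell^{1/2}(\ell|c|^{2/3})^{-3/2}+\ell|c|^{1/3}(\ell|c|^{2/3})^{-2}\Big)\le\frac C{\ell|c|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) For $f\in\vX$, put $\bar f=\max(f,-\sqrt{\mu_c})$. Then $|\bar f|\le|f|$ and $|\bar f-\bar f'|\le|f-f'|$. Let $\Psi(f)$ be the solution of \eqref{int} with $g=\Gamma_c(\bar f,\bar f)$. By Theorem \ref{linear}, \eqref{h} and Lemma \ref{bil}, there is a constant $C_0$ such that
\[
\tn{\Psi(f)}\le C_0|c|+\frac{C_0}{\ell|c|}\tn f^2,\qquad
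\tn{\Psi(f)-\Psi(f')}\le\frac{C_0}{\ell|c|}\big(\tn f+\tn{f'}\big)\tn{f-f'}.
\]
When $\ell\ge8C_0^2$, $\Psi$ is a contraction of the ball $\{\tn f\le2C_0|c|\}$ of $\vX$. Its fixed point $f$ satisfies \eqref{inf} and \eqref{size}, and $F=\mu_c+\sqrt{\mu_c}f$ satisfies \eqref{BC}.

Let us show that $\phi=\bar f-f$ is zero. In $O$ this is clear, because $F=M_\theta$ there. One has $0\le\phi\le|f|$, so $\phi\in\vX$. The positive part of $F$ is $F_+=\mu_c+\sqrt{\mu_c}\bar f$. The equation $v\cdot\na_xf+L_cf=\Gamma_c(\bar f,\bar f)$ can be written as
\[
v\cdot\na_xf=\mu_c^{-1/2}Q(F_+,F_+)+L_c\phi\qquad\text{in }\Om .
\]
Where $\phi>0$, one has $v\cdot\na_x\phi=-v\cdot\na_xf$ and $F_+=0$, hence $Q(F_+,F_+)\ge0$. It follows that
\[
\phi\,v\cdot\na_x\phi+\phi\,L_c\phi\le0\qquad\text{a.e. in }\Om\times\bR^3 .
\]
The integral in \eqref{BC} equals $(2\pi)^{-1/2}+O(|c|)$, which is positive. So $\phi=0$ on $\p\Om$ for $v\cdot n>0$, and the boundary term in \eqref{green} for $\phi$ is nonpositive. By \eqref{far},
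\[
\int_\Om\chi_R\,(L_c\phi,\phi)\,dx\le CR^{-1/3}\|\phi\|^2_{L^{3,\infty}_4}\longrightarrow0 .
\]
Thus $\phi(x,\cdot)\in N_c$ for almost every $x\in\Om$. But $\phi=0$ for $|v|\le1$, since $|f|\le2C_0|c|<\sqrt{\mu_c}$ there. An element of $N_c$ that vanishes on a ball is zero, so $\phi=0$. Therefore $F\ge0$ and $F$ solves \eqref{B}.

(b) Let $f'$ correspond to a solution with the stated bounds, extended by $h$ in $O$. Then $f'\in\vX$ and $\tn{f'}\le2\epsilon\ell|c|+C|c|$. The difference $f-f'$ solves \eqref{int} with $g=\Gamma_c(f+f',f-f')$ and with $h$ replaced by $0$. Theorem \ref{linear} and Lemma \ref{bil} give
\[
\tn{f-f'}\le C(\epsilon+\ell^{-1})\tn{f-f'} .
\]
Hence $f'=f$ if $\epsilon$ and $c_0$ are small. After decreasing $c_0$ once more, the solution found in (a) belongs to this class.

(c) By Lemma \ref{bil}, $[\Gamma_c(f,f)]\le C|c|/\ell$. From \eqref{Phi}, \eqref{h} and \eqref{Lambda} we obtain
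\be\label{final}
\Phi(f)=\frac1\ell\Big(-4\pi\eta\,c\cdot v+2\pi\kappa\theta\,\frac{|v|^2-5}2\Big)\sqrt\mu+O\Big(\frac{|c|}{\ell^2}\Big).
\ee
The mass flux $\int(v\cdot n)F\,dv$ vanishes on $\p\Om$ by \eqref{BC}. The Maxwellian $\mu_c$ contributes nothing to $\mathsf D$ and $\mathsf H$, because $\int_{\p\Om}n\,dS=0$. Writing
\[
v=(v-c)+c,\qquad\frac{|v|^2}2=\frac{|v-c|^2-5}2+c\cdot(v-c)+\frac{5+|c|^2}2,
\]
we find
\[
\mathsf D_i=-(\Phi(f),v_i\sqrt\mu),\qquad\mathsf H=\Big(\Phi(f),\frac{|v|^2-5}2\sqrt\mu\Big)-c\cdot\mathsf D .
\]
The functions $v_i\sqrt\mu$ and $\frac12(|v|^2-5)\sqrt\mu$ are orthogonal, with squared norms $1$ and $\frac52$. Thus \eqref{drag} follows from \eqref{final}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{an} L. Arkeryd, A. Nouri, On a Taylor--Couette type bifurcation for the stationary nonlinear Boltzmann equation, J. Stat. Phys. 124 (2006), 401--443.

\bibitem{bu} C. Bardos, S. Ukai, The classical incompressible Navier--Stokes limit of the Boltzmann equation, Math. Models Methods Appl. Sci. 1 (1991), 235--257.

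\bibitem{ce} C. Cercignani, Stokes paradox in kinetic theory, Phys. Fluids 11 (1968), 303--308.

\bibitem{cip} C. Cercignani, R. Illner, M. Pulvirenti, The Mathematical Theory of Dilute Gases, Springer, 1994.

\bibitem{ds} N. Dunford, J. T. Schwartz, Linear Operators, Part I, Interscience, 1958.

\bibitem{ep} R. S. Ellis, M. A. Pinsky, The first and second fluid approximations to the linearized Boltzmann equation, J. Math. Pures Appl. 54 (1975), 125--156.

\bibitem{egm} R. Esposito, Y. Guo, R. Marra, Hydrodynamic limit of a kinetic gas flow past an obstacle, Comm. Math. Phys. 364 (2018), 765--823.

\bibitem{fs} R. Finn, D. R. Smith, On the stationary solutions of the Navier--Stokes equations in two dimensions, Arch. Rational Mech. Anal. 25 (1967), 26--39.

\bibitem{ga} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems, 2nd ed., Springer, 2011.

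\bibitem{ho} L. H\"ormander, Estimates for translation invariant operators in $L^p$ spaces, Acta Math. 104 (1960), 93--140.

\bibitem{kr} M. Korobkov, X. Ren, Uniqueness of plane stationary Navier--Stokes flow past an obstacle, Arch. Ration. Mech. Anal. 240 (2021), 1487--1519.

\bibitem{la} H. Lamb, On the uniform motion of a sphere through a viscous fluid, Phil. Mag. 21 (1911), 112--121.

\bibitem{mk} M. Mokhtar-Kharroubi, Mathematical Topics in Neutron Transport Theory, World Scientific, 1997.

\bibitem{nw} R. Novak, X. P. Wang, On the Kramers--Fokker--Planck equation with decreasing potentials in dimension one, arXiv:1712.01660.

\bibitem{uk} S. Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, Proc. Japan Acad. 50 (1974), 179--184.

\bibitem{ua1} S. Ukai, K. Asano, Steady solutions of the Boltzmann equation for a gas flow past an obstacle, I. Existence, Arch. Rational Mech. Anal. 84 (1983), 249--291.

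\bibitem{ua2} S. Ukai, K. Asano, Steady solutions of the Boltzmann equation for a gas flow past an obstacle, II. Stability, Publ. Res. Inst. Math. Sci. 22 (1986), 1035--1062.

\bibitem{uyz} S. Ukai, T. Yang, H. Zhao, Exterior problem of Boltzmann equation with temperature difference, Commun. Pure Appl. Anal. 8 (2009), 473--491.

\bibitem{ys} K. Yamamoto, K. Sera, Flow of a rarefied gas past a circular cylinder, Phys. Fluids 28 (1985), 1286--1293.

\end{thebibliography}

\end{document}
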